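\documentclass[11pt]{article}
\usepackage[a4paper, total={6in, 8.5in}]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\usepackage{titlesec}
\titleformat*{\paragraph}{\itshape}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Q}{\mathcal{Q}}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\title{Crossing probabilities for planar percolation\\ without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We develop Russo--Seymour--Welsh theory for positively associated planar percolation that is invariant only under a lattice of translations. If rectangles of all orientations and sizes are crossed in the short direction with probability bounded below, then the same holds in the long direction. If the model is non-degenerate and has finite range of dependence, then it is subcritical, supercritical, or satisfies box-crossing estimates at every large scale, in linear coordinates adapted to the scale and with absolute constants. This applies to critical Bernoulli percolation on every periodic planar graph.
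\end{abstract}

\section*{Introduction}

Let $G$ be a connected, locally finite graph embedded in the plane and invariant under translations by $\Z^2$. Up to a linear map, every doubly periodic planar graph is of this form. Each edge is declared \emph{open} or \emph{closed} at random, and throughout the paper the law $\P$ of the configuration has two properties:
\begin{itemize}
\item it is invariant under translations by $\Z^2$;
\item it is positively associated.
\end{itemize}
We assume no reflection, no rotation and no self-duality. Site percolation is included, by calling an edge open when both its endpoints are.

Such a model has no preferred Euclidean structure, so we measure rectangles with respect to an ellipse. Our ellipses are filled and centred at the origin, and $B_n$ is the disc of radius $n$. For an ellipse $E$, we call \emph{$E$-coordinates} any linear coordinates in which $E$ is the unit disc. In these coordinates, and for $\rho\ge1$, set
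\begin{align*}
h(E)&=\inf\big\{\P[U\text{ is crossed in the long direction}]: U \text{ is a $3\times1$ rectangle}\big\},\\
e_\rho(E)&=\inf\big\{\P[U\text{ is crossed in the short direction}]: U\text{ is a rotation of }[-\rho,\rho]\times[-1,1]\big\}.
\end{align*}
The first infimum runs over all positions and orientations, the second over rotations about the origin. We write $h^\star$ for the analogue of $h$ for dual crossings (see Section~\ref{sec:background}). Our first result bounds hard crossings in terms of easy ones.

\begin{theorem}\label{thm:rsw}
For every $G$ and $\rho\ge1$, there are $n_0\le n_1$ and an increasing homeomorphism $\psi$ of $[0,1]$ such that, for every translation invariant, positively associated $\P$ and all $n\ge n_1$,
\[
h(B_n)\ge\psi\Big(\inf_{n_0\le m\le n}e_\rho(B_m)\Big).
\]
\end{theorem}

At a critical point, easy crossings are usually obtained from duality and a rotation. Our second result does without the rotation. We say that $\P$ has \emph{finite range} if sets of edges at distance larger than some constant are independent, and that it is \emph{non-degenerate} if each edge is open with probability in $(0,1)$. Let $\theta(n)$ and $\theta^\star(n)$ be the probabilities that $B_1$ is joined to the complement of $B_n$ by an open path and by a dual path, respectively.

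\begin{theorem}\label{thm:tri}
There are absolute constants $c,C,\alpha>0$ such that every translation invariant, positively associated, non-degenerate measure of finite range, on any graph $G$ as above, satisfies exactly one of the following.
\begin{itemize}
\item[(i)] $\theta(n)$ decays exponentially.
\item[(ii)] $\theta^\star(n)$ decays exponentially, and there is almost surely an infinite open cluster.
\item[(iii)] There are ellipses $(E_k)_{k\ge0}$ such that, for all $k$,
\[
2E_k\subset E_{k+1}\subset CE_k,\qquad h(E_k)\ge c,\qquad h^\star(E_k)\ge c .
\]
Moreover $\theta(n)\le n^{-\alpha}$ and $\theta^\star(n)\le n^{-\alpha}$ for all large $n$.
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor}
Critical Bernoulli bond or site percolation on any graph $G$ as above satisfies (iii). If, in some linear coordinates, $G$ is invariant under a rotation of order at least $3$, then the usual box-crossing property holds: $h(B_n)$ and $h^\star(B_n)$ are bounded away from $0$ for large $n$.
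\end{corollary}

\subsection*{Comments}

\paragraph{1. Universality.} In case (iii), the crossing probability of a rectangle of given dimensions in $E_k$-coordinates (with sides at least $1$) is bounded away from $0$ and $1$. These bounds and the exponent $\alpha$ do not depend on the graph, the measure or its range.

\paragraph{2. What remains open.} For Bernoulli percolation one expects the ellipses $E_k$ to have bounded eccentricity on every periodic graph. We do not prove this in general. We show that their shape changes by a bounded amount from one scale to the next, and that the eccentricity is bounded when there is a rotation of order at least $3$. The latter case includes lattices with no mirror symmetry, such as the Archimedean lattice $(3^4,6)$.

\paragraph{3. Lower scales.} Under all the symmetries of the square lattice, K\"ohler-Schindler and Tassion \cite{KT} relate easy and hard crossings at a single scale. Theorem~\ref{thm:rsw} involves the lower scales as well, and this is unavoidable: in Section~\ref{sec:example} we construct measures for which $e_{10}(B_n)$ is arbitrarily close to $1$ while $h(B_n)$ is arbitrarily close to $0$.

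\paragraph{4. The other hypotheses.} The two examples with diagonal lines in \cite{KT} show that Theorem~\ref{thm:rsw} fails if only axis-parallel rectangles are tested, or if positive association is dropped. Theorem~\ref{thm:tri} needs some decorrelation. On the square lattice, open no edge with probability $\varepsilon$, all edges with probability $\varepsilon$, and exactly the horizontal edges otherwise. This measure is positively associated, and for small $\varepsilon$ it falls in none of the three cases.

\subsection*{Previous works}

The original arguments of Russo \cite{Russo} and Seymour and Welsh \cite{SW} use independence and a reflection, as does Kesten's treatment of periodic graphs \cite{Kesten}. Independence was removed in stages by Bollob\'as and Riordan \cite{BR06}, Tassion \cite{Tassion}, and K\"ohler-Schindler and Tassion \cite{KT}. The last paper needs only positive association and invariance under the translations, rotations and reflections of the square lattice.

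The closest result without these symmetries is due to Bollob\'as and Riordan \cite{BR10}. For independent, self-dual models on periodic hyperlattices, they prove an RSW lemma under minimal symmetry assumptions and obtain circuits around large ellipses of uncontrolled shape. The use of ellipses goes back to that paper. Aspect ratios that depend on the scale also occur in oriented percolation \cite{DTT}. On the qualitative side, Sheffield \cite{Sheffield} proved non-coexistence of unique primal and dual infinite clusters with no symmetry other than translations.

Much more is known in the presence of exact identities. The star--triangle transformation gives box-crossing estimates and universality on isoradial graphs \cite{GM,HM}, and a recent preprint \cite{OAIa} establishes Cardy's formula for bond percolation on the square lattice. Another preprint \cite{OAIb} shows that critical Bernoulli bond percolation has no infinite cluster on any quasi-transitive graph with $p_c<1$. To our knowledge, neither crossing estimates nor a polynomial bound on $\theta(n)$ were known at criticality on a general periodic planar graph.

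We borrow two ideas. The three-step scheme of Section~\ref{sec:quasi} (construction, cascading and closing of quasi-crossings) is that of \cite{KT}, although our quasi-crossing is a different event and its cascading property has a different proof. Comparing at successive scales the length of a boundary segment from which crossings start, as we do in Section~\ref{sec:frames}, is an idea of \cite{Tassion}.

\subsection*{Organization of the paper}

Section~\ref{sec:background} fixes notation and Section~\ref{sec:sketch} outlines the arguments. Section~\ref{sec:two} contains an elementary gluing lemma. The two main tools, quasi-crossings and good frames, are developed in Sections~\ref{sec:quasi} and~\ref{sec:frames}. The results above are proved in Section~\ref{sec:proofs}, and Section~\ref{sec:example} gives the one-scale counterexample.

\section{Background and notation}\label{sec:background}

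\paragraph{Colours and duality.} Edges are drawn as polygonal arcs, and every compact set meets finitely many of them. We give the plane two \emph{colours}: the \emph{primal} set is the union of the vertices and the open edges, and the \emph{dual} set is its complement. A \emph{path} is a continuous curve. It is open, or primal, if it lies in the primal set, and dual if it lies in the dual set. Paths of different colours are disjoint. A rectangle is crossed from left to right by one colour if and only if it is not crossed from bottom to top by the other. We write $h_\kappa$ for $h$ or $h^\star$ according to the colour $\kappa$. Everything in this section and in Sections~\ref{sec:two}--\ref{sec:frames} holds for both colours.

\paragraph{Positive association.} Events asserting the existence of paths of one given colour are all increasing or all decreasing, hence positively correlated. For such events we also have the square-root trick,
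\[
\max_{i\le k}\P[\E_i]\ge1-\big(1-\P[\E_1\cup\dots\cup\E_k]\big)^{1/k}.
\]
The translate of an event $\E$ by $z$ is denoted by $z+\E$.

\paragraph{Standard gluing.} There is an absolute constant $C_0$ such that the following hold for $L\ge1$.
\begin{itemize}
\item[(G1)] In $E$-coordinates, each $L\times1$ rectangle is crossed in the long direction with probability at least $h(E)^{C_0L}$.
\item[(G2)] If $E\subset E'\subset LE$, then $h(E')\ge h(E)^{C_0L}$.
\item[(G3)] With probability at least $h(E)^{C_0}$, the closure of $3E\setminus E$ contains an open circuit that meets every path from $E$ to the complement of $3E$.
\end{itemize}
Statements (G1) and (G3) follow by intersecting crossings of overlapping rectangles. For (G2), a $3\times 1$ rectangle in $E'$-coordinates is, in $E$-coordinates, a parallelogram of diameter at most $4L$ whose long sides bound a strip of width at least $1$. Apply (G1) to a $4L\times1$ rectangle in this strip.

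\paragraph{Finite range.} When $\P$ is non-degenerate and of finite range, we fix an integer $r\ge20$ such that regions at distance at least $r$ have independent colourings, and such that $h(B_r)>0$ and $h^\star(B_r)>0$. The last condition holds for large $r$, because by positive association any finite set of edges is entirely open, or entirely closed, with positive probability. For the same reason, and by independence, each colour almost surely crosses a given infinite strip arbitrarily far in both directions. Hence the components of either colour within the strip are almost surely bounded.

\section{Sketch of proof}\label{sec:sketch}

Say that an event is likely if its probability is bounded below. Suppose that a rectangle $H$ is likely to be crossed horizontally, and that a narrower and taller rectangle $V$ is likely to be crossed vertically. Crossings of translates of $H$ and $V$ must meet for a whole range of relative positions, so they can be chained in any direction (Lemma~\ref{lem:two}). Both proofs aim to find such a pair.

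For Theorem~\ref{thm:rsw}, let $D$ be a disc at the last scale where hard crossings are likely. A quasi-crossing at a larger scale is a connection between two distant translates of $D$, which we call holes. Translates of a quasi-crossing form a long thin chain that is open except in the holes. If quasi-crossings are unlikely at the next scale, then easy crossings at that scale contain long subpaths avoiding the holes. We lay translates of such a subpath across the chain, more of them than there are links. Two of them meet the same link and form a cluster that is wider than the subpath but not taller, and this leads to a pair $H,V$. So either hard crossings are likely again, or quasi-crossings persist with no loss in the constant. In the second case we eventually fill the holes with circuits.

For Theorem~\ref{thm:tri}, the main task is to find the ellipses. A bridge is a path in a strip that joins two points of one side and passes around a given segment of that side. A system of coordinates is good if bridges are likely along both axes. We show that every good system leads to a coarser one. If the segments that can be bridged grow quickly with the width of the strip, we dilate the coordinates. If not, crossings of the strip are well localized and can be chained along some line. Then either transversal crossings are likely and we have a pair $H,V$, or paths follow that line and we stretch the coordinates along it. To show that the stretched system is good, we use independence in the following way: when two paths can be joined at many independent places, joining them costs almost nothing (Lemma~\ref{lem:free}).

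This gives hard crossings for one colour at each scale. Outside cases (i) and (ii), the other colour then has easy crossings, and the quasi-crossing argument turns these into hard crossings.

\section{From two crossings to all crossings}\label{sec:two}

\begin{lemma}\label{lem:two}
Let $0<w\le L$, and suppose that in $E$-coordinates every point is within distance $w/20$ of the lattice of periods. Let $H$ and $V$ be axis-parallel rectangles with sides at most $L$, such that $H$ is wider than $V$ by at least $w$ and $V$ is taller than $H$ by at least $w$. Then
\[
h(4LE)\ge\big(\P[H\text{ is crossed horizontally}]\cdot\P[V\text{ is crossed vertically}]\big)^{65L/w}.
\]
\end{lemma}

\begin{proof}
Take any $12L\times4L$ rectangle. Extend its long axis by $2L$ at each end, and mark points on this segment at spacing $w/4$. There are at most $65L/w$ marks. Place lattice translates of $H$ and $V$ alternately at the marks, each centred within $w/20$ of its mark. Consecutive centres are less than $w/2$ apart, so consecutive rectangles form a cross and their crossings intersect. Each rectangle lies within distance $L$ of its mark. The union of the crossings therefore contains a long crossing of the given rectangle, and we conclude by positive association.
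\end{proof}

\section{Quasi-crossings}\label{sec:quasi}

\subsection{Definition}

Fix $\rho\ge1$, $K=1000\rho$ and $K'\ge K$. In this section $(E_k)_{k\ge0}$ is a sequence of ellipses with
\begin{equation}\label{eq:seq}
B_{10^5\rho K'}\subset E_0,\qquad KE_k\subset E_{k+1}\subset K'E_k .
\end{equation}
In $E_k$-coordinates, every point is then within $10^{-5}/(\rho K')$ of the lattice of periods. Here ``bounded'' means bounded in terms of $\rho$ and $K'$, and $f$ denotes an increasing homeomorphism of $[0,1]$ that depends only on $\rho$ and $K'$. By taking a minimum, we may use the same $f$ in the next three lemmas. No independence is assumed.

Let $|\cdot|_k$ be the norm with unit ball $E_k$. For $J<k$ and $z\in\Z^2$, let $\Q(k,J;z)$ be the event that an open path in $5\rho E_k$ joins $E_J$ to $z+E_J$. It is empty unless $|z|_k\le6\rho$. Set
\[
q(k,J)=\max\big\{\P[\Q(k,J;z)]:z\in\Z^2,\ |z|_k\ge1/10\big\}.
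\]
Lattice translates of $E_J$ are called \emph{holes}. We will use the following observation, in $E_k$-coordinates.
\begin{itemize}
\item[($\ast$)] If an open path in $[-\rho,\rho]\times[-1,1]$ meets the holes centred at $\zeta$ and $\zeta'$, then $\zeta+\Q(k,J;\zeta'-\zeta)$ occurs.
\end{itemize}

\subsection{Construction of quasi-crossings}

\begin{lemma}\label{lem:start}
For all $J\ge0$, we have $q(J+1,J)\ge f(e_\rho(E_{J+1}))$.
\end{lemma}

\begin{proof}
In $E_{J+1}$-coordinates, cover $[-\rho,\rho]\times[-1,1]$ by a bounded number of holes. The endpoints of a vertical crossing lie in two holes whose centres are at distance at least $1$. Apply ($\ast$) and the square-root trick.
\end{proof}

\subsection{Cascading property}

\begin{lemma}\label{lem:cascade}
Let $J<k$ and $p=e_\rho(E_{k+1})$. Then
\[
q(k+1,J)\ge f(p)\qquad\text{or}\qquad h(E_{k+2})\ge f\big(p\cdot q(k,J)\big).
\]
\end{lemma}

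\begin{proof}
We may assume that $q:=q(k,J)>0$. Let $z$ attain this maximum, and choose $E_{k+1}$-coordinates in which $z=(\delta,0)$ with $\delta>0$. Then $1/(10K')\le\delta\le1/100$. Set
\[
M=\lceil10\rho/\delta\rceil,\qquad w=\delta/(100\rho),\qquad\eta=w/100 .
\]

\emph{The chain.} With probability at least $q^{2M}$, the events $jz+\Q(k,J;z)$ occur for all $-M\le j<M$. They provide $2M$ open paths, which we call \emph{links}. The links and the holes centred at $jz$, $|j|\le M$, form a connected set. It lies in the band $\{|y|\le1/100\}$ and joins $-Mz$ to $Mz$.

\emph{A path that avoids the holes.} Choose a set $W$ of lattice vectors, of bounded cardinality, such that every point of norm at most $10\rho$ is within $\eta$ of $W$. Let
\[
Z=\{jz-g:|j|\le M,\ g\in W\}.
\]
Let $\E$ be the event that some open path in $[-\rho,\rho]\times[-1,1]$ avoids $Z+E_J$ and crosses a horizontal band of height $1/2$ from bottom to top, staying inside that band.

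Consider a vertical crossing of $[-\rho,\rho]\times[-1,1]$. It may meet two holes with centres in $Z$ at distance at least $1/10$ from each other. If not, the holes centred in $Z$ that it meets all lie in a horizontal band of height $1/5$, and a subpath realizes $\E$. By ($\ast$) and the square-root trick, $q(k+1,J)\ge f_1(p)$ or $\P[\E]\ge f_1(p)$, where $f_1,f_2,\dots$ denote homeomorphisms of the same kind as $f$. We may assume the second alternative.

\emph{Two heights with nearly the same width.} Let $\gamma$ realize $\E$. For $0\le i\le 1/(4w)$, stop $\gamma$ when it first rises $1/4+iw$ above its starting point. The widths of these initial pieces increase with $i$ and are at most $2\rho$. There are at least $20\rho/\delta$ increments, so two consecutive pieces $\gamma',\gamma''$ have widths differing by at most $\delta/10$.

Call two rectangles $\eta$-close if their corresponding sides have coordinates within $\eta$ of each other. Up to $\eta$-closeness, there is a bounded number of possibilities for the bounding boxes of $\gamma'$ and $\gamma''$. By the square-root trick, we find deterministic rectangles $U',U''$ such that:
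\begin{itemize}
\item $U'$ has width $X\le2\rho$ and height $Y\in[1/4,1/2]$, while $U''$ has width at most $X+\delta/10$ and height $Y+w$;
\item with probability at least $f_2(p)$, there are open paths $\gamma',\gamma''$ with bounding boxes $\eta$-close to $U',U''$, and $\gamma'$ avoids $Z+E_J$.
\end{itemize}
In particular, a rectangle $V$ of width $X+\delta/10+2\eta$ and height $Y+w-2\eta$ is crossed vertically with probability at least $f_2(p)$.

\emph{Two translates meet the same link.} For each integer $\ell$ such that $x_\ell:=\ell\delta/2$ lies in $[-7\rho,7\rho]$, choose $g_\ell\in W$ such that $g_\ell+U'$ is $\eta$-close to
\[
U_\ell=[x_\ell,x_\ell+X]\times[-1/8,Y-1/8].
\]
The set $g_\ell+Z$ contains every $jz$ with $|j|\le M$. So, with probability at least $f_2(p)$, there is an open path $\gamma_\ell$ that avoids the holes of the chain and has bounding box $2\eta$-close to $U_\ell$. By positive association, the chain and all the paths $\gamma_\ell$ exist with probability at least $f_3(pq)$.

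Each $\gamma_\ell$ crosses the band $\{|y|\le1/100\}$ within $\{|x|<10\rho\}$. It therefore meets the chain, and does so on a link. There are at least $28\rho/\delta-1>2M$ indices, so two paths $\gamma_\ell,\gamma_{\ell'}$ with $\ell<\ell'$ meet the same link. Their union with that link contains a horizontal crossing of
\[
H_\ell=[x_\ell+2\eta,\;x_\ell+X+\delta/2-2\eta]\times[-1/8-2\eta,\;Y-1/8+2\eta].
\]
By the square-root trick, some fixed $H_\ell$ is crossed with probability at least $f_4(pq)$. It is wider than $V$ by $2\delta/5-6\eta\ge w/2$, and $V$ is taller by $w-6\eta\ge w/2$. Lemma~\ref{lem:two}, with margin $w/2$ and $L=3\rho$, gives $h(12\rho E_{k+1})\ge f_5(pq)$. We conclude by (G2).
\end{proof}

\subsection{Closing property}

\begin{lemma}\label{lem:close}
For $J<k$, we have $h(E_{k+2})\ge f\big(e_\rho(E_{k+1})\cdot q(k,J)\cdot h(E_J)\big)$.
\end{lemma}

\begin{proof}
Take the chain of the previous proof, and surround each of its holes by a circuit as in (G3). Since $|z|_k\ge1/10>4/K$, each link meets the circuits at both its ends. We obtain an open horizontal crossing of $[-9\rho,9\rho]\times[-1/100,1/100]$ with probability at least $q(k,J)^{2M}h(E_J)^{C_0(2M+1)}$. Apply Lemma~\ref{lem:two} with $V=[-\rho,\rho]\times[-1,1]$, $w=1$ and $L=18\rho$, and then (G2).
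\end{proof}

The three lemmas combine as follows.

\begin{proposition}\label{prop:cascade}
There is an increasing homeomorphism $F$ of $[0,1]$, depending only on $\rho$ and $K'$, such that under \eqref{eq:seq}, for all $k$,
\[
h(E_k)\ge F\big(\min\{h(E_0),e_\rho(E_1),\dots,e_\rho(E_k)\}\big).
\]
\end{proposition}

\begin{proof}
Let $p$ be the minimum and $p'=\min\{p,f(pf(p))\}$. Let $J\le k$ be the largest index with $h(E_J)\ge p'$; the index $0$ has this property. If $J\ge k-2$, apply (G2). Otherwise, Lemma~\ref{lem:start} gives $q(J+1,J)\ge f(p)$. If $q(i,J)\ge f(p)$ for some $J<i\le k-3$, then the second alternative of Lemma~\ref{lem:cascade} would give $h(E_{i+2})\ge p'$, against the choice of $J$. So $q(i+1,J)\ge f(p)$. By induction $q(k-2,J)\ge f(p)$, and Lemma~\ref{lem:close} yields $h(E_k)\ge f(pf(p)p')$.
\end{proof}

\section{Bridges and good frames}\label{sec:frames}

In this section $\P$ is non-degenerate and has finite range. We fix $s=10^{-3}$.

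\subsection{Definition}

A \emph{frame} is a pair $(u,v)$ of linearly independent vectors of $\Z^2$ whose \emph{ellipse} $\{xu+yv:x^2+y^2\le1\}$ contains $B_r$. Given a frame, we work in the coordinates $(x,y)$. In these coordinates $\P$ is invariant under integer translations, and regions at distance at least $1$ are independent.

Consider a \emph{slab} $S=[x,x+d]\times\R$ and an interval $I=[a,a']$. An \emph{arm from $I$} is a path in $S$ from $\{x\}\times I$ to the right side of $S$. A \emph{bridge over $I$} is a path in $S$ from $\{x\}\times(-\infty,a]$ to $\{x\}\times[a',\infty)$. Set
\[
b_1(d,a)=\max_{\kappa}\,\P\big[[0,d]\times\R\text{ contains a bridge of colour $\kappa$ over }[0,a]\big],
\]
and define $b_2(d,a)$ in the same way with the axes exchanged. Both increase with $d$. The frame is \emph{$n$-good} if
\[
b_1(n,1)\ge s\quad\text{and}\quad b_2(n,1)\ge s .
\]
The two maxima may be attained by different colours.

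Components in a slab are bounded, so duality in a large box shows that almost surely there is a bridge of one colour over $I$ if and only if there is no arm of the other colour from $I$. This has two consequences, the second by positive association.
\begin{itemize}
\item[(B1)] If $b_1(d,a)<s$, then each colour has an arm from $[0,a]$ in $[0,d]\times\R$ with probability greater than $1-s$.
\item[(B2)] Suppose that $[0,n]\times\R$ contains a $\kappa$-bridge over $[0,1]$ with probability at least $s$. Then each slab $[x,x+n]\times\R$ with $x\in\Z$ contains a $\kappa$-bridge over any given interval of integer length $a$ with probability at least $s^{a+1}$.
\end{itemize}

\subsection{Tools for joining arms}

\begin{lemma}\label{lem:hull}
Suppose that a slab contains two arms from $I$ and a bridge over $I$, all of colour $\kappa$. Then the arms are joined by a $\kappa$-path inside the convex hull of their union.
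\end{lemma}

\begin{proof}
Assume that the arms are disjoint. The bridge meets both, so it has a subpath that joins them and meets them only at its endpoints. Suppose that a point of this subpath lies outside the convex hull, say above it. The vertical ray going up from that point avoids both arms. Then each arm can be reached from the upper end of the slab without meeting the other. This is impossible, because of two disjoint crossings of a slab, the upper one separates the lower one from the upper end.
\end{proof}

The next lemma is a second moment bound, similar to the usual $\ell^2$ bound on influences. The probabilities of the events $\B_i$ enter only through the error term.

\begin{lemma}\label{lem:free}
Let $\A_i,\B_i$, $1\le i\le N$, be events that are all increasing or all decreasing. Suppose that the $\B_i$ are independent with $\P[\B_i]\ge\beta>0$, and that $\A_i\cap\B_i\subset\E$ for all $i$. Then
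\[
\P[\E]\ge\min_i\P[\A_i]-(N\beta)^{-1/2}.
\]
\end{lemma}

\begin{proof}
The variable $X=\frac1N\sum_i\mathbf 1_{\B_i}/\P[\B_i]$ has mean $1$ and variance at most $1/(N\beta)$. By positive association,
\[
\min_i\P[\A_i]\le\frac1N\sum_i\frac{\P[\A_i\cap\B_i]}{\P[\B_i]}\le\mathbb E[X\mathbf 1_\E]\le\P[\E]+\mathbb E|X-1| .\qedhere
\]
\end{proof}

We will apply it with $\P[\A_i]\ge1/36$ and $N\beta\ge10^4$, which gives $\P[\E]>s$.

\paragraph{Feet and medians.} Suppose that a path starts outside a slab $S$ and reaches its far side. Its \emph{first traversal} of $S$ runs from the last visit to the near side before the first visit to the far side, up to that first visit. The \emph{foot} of the path in $S$ is the height of the left endpoint of this traversal. The traversal, read from left to right, is an arm from any interval containing the foot. Two disjoint traversals have their left endpoints in the same order as their right endpoints.

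Let $\Gamma$ be a family of paths that lie in a fixed strip, start from a fixed bounded segment, and traverse $S$. Suppose that with probability at least $1/3$, some path of $\Gamma$ has colour $\kappa$. The \emph{median} of $\Gamma$ in $S$ is the largest integer $m$ satisfying the first of the inequalities
\begin{equation}\label{eq:median}
\P[\text{some $\kappa$-path of $\Gamma$ has foot}\ge m]\ge\tfrac16,\qquad
\P[\text{some $\kappa$-path of $\Gamma$ has foot}\le m+1]\ge\tfrac16 .
\end{equation}
It exists because components in a strip are bounded. The second inequality follows from maximality.

\subsection{Growth of bridges}

\begin{lemma}\label{lem:growth}
Let $d,a,N$ be positive integers and $N\beta\ge10^4$. Suppose that, for some colour $\kappa$, each slab $[x,x+d]\times\R$ with $x\in\Z$ contains a $\kappa$-bridge over any given interval of length $2a+1$ with probability at least $\beta$. Then $b_1(2Nd,a)\ge s$.
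\end{lemma}

\begin{proof}
Suppose not. Let $\Gamma$ be the family of arms from $[0,a]$ in $[0,2Nd]\times\R$. By (B1) it has a median $m_i$ in $S_i=[(2i-1)d,2id]\times\R$, for $1\le i\le N$. Let $\A_i$ be the event that there are a $\kappa$-arm from $[0,a]$ with foot at least $m_i$ in $S_i$, and a $\kappa$-arm from $[2a,3a]$ with foot at most $m_i+2a+1$ in $S_i$. By \eqref{eq:median}, translation invariance and positive association, $\P[\A_i]\ge1/36$.

If the two arms are disjoint, their feet are in the same order as their starting points, so both feet lie in $I_i=[m_i,m_i+2a+1]$. Let $\B_i$ be the event that $S_i$ contains a $\kappa$-bridge over $I_i$. On $\A_i\cap\B_i$ the two arms are connected, so $[0,2Nd]\times\R$ contains a $\kappa$-bridge over $[a,2a]$. The $\B_i$ are independent, and Lemma~\ref{lem:free} gives $b_1(2Nd,a)>s$, a contradiction.
\end{proof}

We can now compare good frames with hard crossings.

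\begin{lemma}\label{lem:equiv}
Consider a frame with ellipse $E$.
\begin{itemize}
\item[(a)] If $h_\kappa(E)\ge p>0$ for some colour $\kappa$, then the frame is $n$-good for all $n\ge n(p)$.
\item[(b)] If the frame is $n$-good for an integer $n\ge20$, then $h_\kappa(36nE)\ge p(n)>0$ for some colour $\kappa$.
\end{itemize}
The functions $n(\cdot)$ and $p(\cdot)$ do not depend on the model.
\end{lemma}

\begin{proof}
(a) A vertical crossing of $[x,x+1]\times[y-1,y+4]$ and horizontal crossings of its two end squares give a bridge over $[y,y+3]$. By (G1), Lemma~\ref{lem:growth} applies to both axes with $d=a=1$ and with $\beta$ a fixed power of $p$.

(b) Let $\kappa$ and $\kappa'$ attain $b_1(n,1)$ and $b_2(n,1)$. By (B2), the colour $\kappa$ crosses $[0,n]\times[0,9n]$ vertically with probability at least $s^{9n+1}$. The same bound holds for a horizontal $\kappa'$-crossing of $[0,9n]\times[0,n]$. If $\kappa=\kappa'$, apply Lemma~\ref{lem:two} with $w=n$ and $L=9n$. If $\kappa\ne\kappa'$, then by duality a horizontal $\kappa$-crossing or a vertical $\kappa'$-crossing of $[0,3n]^2$ has probability at least $1/2$, and Lemma~\ref{lem:two} applies to the corresponding colour.
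\end{proof}

\subsection{Change of frame}

The next lemma deals with paths that follow a line for a long distance. It turns bridges along the vertical axis into bridges along that line.

\begin{lemma}\label{lem:flat}
For every integer $T\ge10$, there is an integer $R=R(T)\ge T$ with the following property. Let $(u,v)$ be a frame with ellipse $E$, let $n\ge R$ be a power of $2$, and suppose that $[0,n]\times\R$ contains a $\kappa$-bridge over $[0,1]$ with probability at least $s$. Let $t\in\frac1R\Z$ with $|t|\le T/10$, and assume that in the sheared coordinates $(x,y-tx)$,
\begin{equation}\label{eq:flat}
\P\big[\text{$\kappa$ crosses $[-Rn,Rn]\times[0,Tn]$ vertically}\big]\le s .
\end{equation}
Then $(2R(u+tv),2Tv)$ is an $(n/2)$-good frame, and its ellipse $E'$ satisfies $2E\subset E'\subset RTE$.
\end{lemma}

\begin{proof}
Set $\beta=s^{20T+2}$, $N=10^4/\beta$ and $R=16N$. The matrix of the new frame in the old one has norm at most $RT$, and the entries of its inverse are at most $1/20$ in absolute value. This gives the inclusions.

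We now work in the sheared coordinates. Vertical slabs are unchanged, and $\P$ is invariant under translation by $(R,0)$. We must show that
\[
b_1(Rn,2T)\ge s\quad\text{and}\quad b_2(Tn,2R)\ge s.
\]
The first inequality is not affected by the shear, and follows from (B2) and Lemma~\ref{lem:growth}. Suppose that the second fails, and let $\Omega=\R\times[0,Tn]$. By duality, with probability greater than $1-s$ a $\kappa$-path in $\Omega$ joins $I=[0,2R]\times\{0\}$ to the top of $\Omega$. By \eqref{eq:flat}, one of the two lines $x=\pm Rn$ is therefore joined to $I$ by a $\kappa$-path in $\Omega$ with probability at least $1/3$.

Assume first that it is the line $x=Rn$. Let $\Gamma$ be the family of paths in $\Omega$ from $I$ to this line, and let $\Gamma'=\Gamma-(4R,0)$. Let $\E$ be the event that $I$ and $I-(4R,0)$ are joined by a $\kappa$-path in $\Omega$. Such a path is a bridge over $[-2R,0]$, so $\P[\E]<s$.

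For $1\le j\le n/8$, let $m_j\in[0,Tn]$ be the median of $\Gamma$ in the slab
\[
S_j=[4Rj,4Rj+n]\times\R .
\]
By translation invariance, the median of $\Gamma'$ in $S_j$ is $m_{j+1}$. For $j<n/8$, let $\A_j$ be the event that there are $\kappa$-paths $\gamma\in\Gamma$ and $\gamma'\in\Gamma'$ whose feet in $S_j$ are at least $m_j$ and at most $m_{j+1}+1$, respectively. Then $\P[\A_j]\ge1/36$.

If $\gamma$ and $\gamma'$ meet, then $\E$ occurs. If they do not, stop them when they first reach the right side of $S_j$. They are then disjoint paths from the bottom of a half-strip to its right end, and $\gamma'$ starts further left, so it ends higher. Hence
\begin{equation}\label{eq:sandwich}
m_j\le\operatorname{foot}(\gamma)<\operatorname{foot}(\gamma')\le m_{j+1}+1 .
\end{equation}
Since $\P[\A_j]>\P[\E]$, this happens with positive probability, and so $m_j\le m_{j+1}$.

The increments $m_{j+1}-m_j$ are thus nonnegative and sum to at most $Tn$. At least $n/8-1-n/20\ge n/16$ of them are at most $20T$. Among the corresponding indices we can select $N=R/16$ that differ pairwise by at least $n/(2R)$, because $\lceil n/(2R)\rceil\le n/R$. The selected slabs are at distance at least $n$ from each other.

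For a selected index $j$, let $\B_j$ be the event that $S_j$ contains a $\kappa$-bridge over $[m_j,m_j+20T+1]$. These events are independent and have probability at least $\beta$ by (B2). By \eqref{eq:sandwich}, Lemma~\ref{lem:hull} and the convexity of $\Omega$, we have $\A_j\cap\B_j\subset\E$. Lemma~\ref{lem:free} gives $\P[\E]>s$, a contradiction.

If the line is $x=-Rn$, the same argument applies with $\Gamma'=\Gamma+(4R,0)$, the segment $I+(4R,0)$ and the slabs $S_j=[-4Rj-n,-4Rj]\times\R$. The paths are then stopped on the left side of $S_j$, and again $\gamma'$ ends higher.
\end{proof}

\subsection{Renormalization of good frames}

\begin{lemma}\label{lem:step}
There are absolute constants $n_*$ and $A$ with the following property. If $n\ge n_*$ is a power of $2$ and $E$ is the ellipse of an $n$-good frame, then there is an $(n/2)$-good frame whose ellipse $E'$ satisfies $2E\subset E'\subset AnE$.
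\end{lemma}

\begin{proof}
All constants below are absolute, and in particular independent of $n$. We choose $n_*$ larger than all of them. Let $(u,v)$ be the frame.

\emph{Case 1: bridges grow along both axes.} If $b_1(2n,4)\ge s$ and $b_2(2n,4)\ge s$, then $(4u,4v)$ is $(n/2)$-good. So, after exchanging $u$ and $v$ if necessary, we assume that
\begin{equation}\label{eq:slow}
b_1(2n,4)<s .
\end{equation}
Let $\kappa$ and $\kappa'$ attain $b_1(n,1)$ and $b_2(n,1)$, and let $R_0=R(10)$.

\emph{Case 2: paths follow the vertical axis.} Suppose that $\kappa'$ crosses $[0,10n]\times[-R_0n,R_0n]$ horizontally with probability at most $s$. Then Lemma~\ref{lem:flat} applies to the frame $(v,u)$ with $T=10$ and $t=0$.

From now on we assume that this probability exceeds $s$, and we build a chain of colour $\kappa$. Let $\Gamma$ be the family of arms from $[0,4]$ in $[0,2n]\times\R$.

We first confine these arms. By independence, there is an integer $T_0$ such that, with probability at least $1-s$, both $[0,2n]\times[n,T_0n]$ and $[0,2n]\times[-T_0n,-n]$ are crossed horizontally by $\kappa'$. A $\kappa$-path of $\Gamma$ that leaves $\{|y|\le T_0n\}$ must meet one of these crossings. This is impossible if $\kappa\ne\kappa'$, and it creates a bridge over $[4,8]$ or $[-4,0]$ if $\kappa=\kappa'$. By \eqref{eq:slow}, all $\kappa$-paths of $\Gamma$ stay in $\{|y|\le T_0n\}$ with probability at least $1-3s$.

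Next we localize them. By (B1), the family $\Gamma$ has a median $m$ in $[n,2n]\times\R$. With probability at least $1/36$, there are a $\kappa$-arm from $[0,4]$ with foot at least $m$ and a $\kappa$-arm from $[8,12]$ with foot at most $m+9$. If they meet, there is a bridge over $[4,8]$. If not, both feet lie in $[m,m+9]$. Hence the event
\[
\mathcal L=\big\{\text{some $\kappa$-path of $\Gamma$ stays in $\{|y|\le T_0n\}$ and has its foot in $[m,m+9]$}\big\}
\]
has probability at least $1/36-4s\ge s$. In particular $|m|\le2T_0n$.

Set $T=100T_0$ and $R=R(T)$. Choose $t\in\frac1R\Z$ with $|t-m/n|\le1/R$, so that $|t|\le3T_0$. Consider the events $j(n,m)+\mathcal L$ for $|j|\le3R$. The paths they provide lie in the strip
\[
|y-tx|\le T_0n+6T_0n+3n\le Tn/10 .
\]
The paths with indices $j-1$ and $j$ both contain an arm from $[jm,jm+9]$ in the slab $[jn,(j+1)n]\times\R$. By Lemma~\ref{lem:hull}, a $\kappa$-bridge over this interval joins them inside the strip. By (B2) and positive association, in the coordinates $(x,y-tx)$ we have
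\begin{equation}\label{eq:chain}
\P\big[\text{$\kappa$ crosses $[-3Rn,3Rn]\times[-Tn/10,Tn/10]$ horizontally}\big]\ge s^{11(6R+1)} .
\end{equation}

\emph{Case 3: paths follow the chain.} If \eqref{eq:flat} holds, then Lemma~\ref{lem:flat} provides the new frame.

\emph{Case 4: paths cross the chain.} If \eqref{eq:flat} fails, apply Lemma~\ref{lem:two} in the sheared coordinates to the rectangles in \eqref{eq:chain} and \eqref{eq:flat}, with $w=n$ and $L=6Rn$. The unit disc of these coordinates lies between $E/T$ and $TE$. So (G2) gives
\[
h_\kappa(24RTnE)\ge p_1,
\]
where $p_1>0$ does not depend on $n$. By Lemma~\ref{lem:equiv}(a), the frame $24RTn\cdot(u,v)$ is $(n/2)$-good, provided that $n_*\ge2n(p_1)$.
\end{proof}

\begin{proposition}\label{prop:ellipses}
There are absolute constants $c_1,C_1>0$ such that every non-degenerate measure of finite range admits ellipses $E_k\supset B_r$, $k\ge0$, with
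\[
2E_k\subset E_{k+1}\subset C_1E_k\quad\text{and}\quad\max\{h(E_k),h^\star(E_k)\}\ge c_1 .
\]
\end{proposition}

\begin{proof}
We may take $n_*\ge20$ to be a power of $2$. Since $h(B_r)>0$, Lemma~\ref{lem:equiv}(a) shows that the frame $((r,0),(0,r))$ is $n$-good for some power of two $n\ge n_*$, which depends on the model. Finitely many applications of Lemma~\ref{lem:step} give an $n_*$-good frame. An $(n_*/2)$-good frame is $n_*$-good, so we can continue to apply the lemma with $n=n_*$ indefinitely. Multiply the resulting ellipses by $36n_*$ and use Lemma~\ref{lem:equiv}(b).
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm:rsw}}

Choose $n_0\ge10^8\rho^2$ so large that every open path of diameter at least $2n_0$ visits two vertices that differ by a nonzero vector of $\Z^2$. This is possible because edges have bounded diameter and there are finitely many orbits of vertices. Set $m=10\rho n_0$ and $n_1=16\rho m$. Let $n\ge n_1$, and let $p$ be the infimum in the statement.

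An easy crossing at scale $n_0$ contains a path of $G$ in $B_{2\rho n_0}$ whose endpoints differ by a nonzero vector of $\Z^2$. There are finitely many such self-avoiding paths. By the square-root trick, one of them, $\pi$, is open with probability at least $\psi_1(p)$, where $\psi_1,\psi_2,\psi_3$ are increasing homeomorphisms depending only on $G$ and $\rho$. Let $z$ be the difference of its endpoints.

The translates $jz+\pi$ join up end to end and stay within distance $m/5$ of the line $\R z$. Take this line as the horizontal axis. Then $[-2\rho m,2\rho m]\times[-m/5,m/5]$ is crossed horizontally with probability at least $\psi_2(p)$, and $[-\rho m,\rho m]\times[-m,m]$ is crossed vertically with probability at least $p$. Lemma~\ref{lem:two}, with $w=m$ and $L=4\rho m$, gives $h(B_{n_1})\ge\psi_3(p)$.

Apply Proposition~\ref{prop:cascade} with $K'=K$ and $E_k=B_{K^kn_1}$, at the largest $k$ such that $K^kn_1\le n$. The theorem follows by (G2).\qed

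\subsection{Proof of Theorem~\ref{thm:tri}}

We start from the classical finite-size criterion.

\begin{lemma}\label{lem:peierls}
There is an absolute constant $\varepsilon_0>0$ such that, for every ellipse $E\supset B_r$, the bound $h(E)>1-\varepsilon_0$ implies (ii), and the bound $h^\star(E)>1-\varepsilon_0$ implies (i).
\end{lemma}

\begin{proof}
Suppose that $h_\kappa(E)>1-\varepsilon_0$. In $E$-coordinates, tile the plane by unit squares. Call a square good if the four $3\times1$ rectangles that form the ring around it have long crossings of colour $\kappa$. Each square is bad with probability at most $4\varepsilon_0$, and these events have a range of dependence bounded by an absolute constant. For small $\varepsilon_0$, the Peierls argument shows that chains of bad squares (with diagonal adjacency allowed) have exponential tails, and that good squares percolate. Crossings around adjacent good squares intersect. A path of the other colour with diameter at least $5$ visits only bad squares.
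\end{proof}

Cases (i) and (ii) are incompatible, since a large square is always crossed by one of the colours. In case (iii), each colour has, with probability at least $c$, a path of diameter of order at least $2^k$ inside a disc of radius $O(C^k)$. By a union bound this excludes (i) and (ii). It remains to prove (iii) under the assumption that
\begin{equation}\label{eq:critical}
\max\{h(E),h^\star(E)\}\le1-\varepsilon_0\quad\text{for all ellipses }E\supset B_r .
\end{equation}
Let $(E_k)$ be given by Proposition~\ref{prop:ellipses}.

\paragraph{Easy crossings.} Fix $\varepsilon\in(0,c_1)$ with $(1-\varepsilon)^{780}>1-\varepsilon_0$. Let $\kappa$ be a colour with $h_\kappa(E_k)\ge c_1$, and use any $E_k$-coordinates. By (G1) and independence, there is an absolute $\rho\ge3$ such that $\kappa$ crosses $[-\rho/3,\rho/3]\times[-3,3]$ vertically with probability at least $1-\varepsilon$.

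Suppose that $\kappa$ also crossed $[-\rho,\rho]\times[-1,1]$ horizontally with probability at least $1-\varepsilon$. After dividing the first coordinate by $\rho/3$, Lemma~\ref{lem:two} with $w=1$ and $L=6$ would contradict \eqref{eq:critical}. So the other colour crosses this rectangle vertically with probability at least $\varepsilon$. The colour $\kappa$ does so with probability at least $c_1$. Thus $e_\rho(E_k)\ge\varepsilon$ for all $k$ and for both colours.

\paragraph{Hard crossings.} Discard finitely many ellipses and pass to an arithmetic subsequence, so that \eqref{eq:seq} holds with an absolute $K'$. By (G2), both $h(E_0)$ and $h^\star(E_0)$ are positive. Proposition~\ref{prop:cascade} then gives
\begin{equation}\label{eq:positive}
\inf_kh(E_k)>0\quad\text{and}\quad\inf_kh^\star(E_k)>0 .
\end{equation}

\paragraph{Absolute constants.} The annuli $3E_k\setminus E_k$ are independent. By \eqref{eq:positive} and (G3), almost surely infinitely many of them contain a dual circuit, and so $q(k,0)\to0$. On the other hand, $q(1,0)\ge f(\varepsilon)$ by Lemma~\ref{lem:start}. Hence there is $k$ with
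\[
q(k,0)\ge f(\varepsilon)>q(k+1,0).
\]
Lemma~\ref{lem:cascade} gives $h(E_{k+2})\ge f(\varepsilon f(\varepsilon))$, which is an absolute constant. Applying Proposition~\ref{prop:cascade} to the sequence that starts at $E_{k+2}$, we get an absolute lower bound $c$ for all later ellipses. The same argument applies to $h^\star$. After discarding finitely many ellipses we have the crossing bounds of (iii), with $C=K'$.

Finally, $B_n$ contains at least $\log n/\log K'-O(1)$ of the annuli $3E_k\setminus E_k$. They are independent, and each contains a circuit of a given colour with probability at least $c^{C_0}$. This bounds $\theta(n)$ and $\theta^\star(n)$ by $n^{-\alpha}$ for large $n$, with $\alpha$ absolute.\qed

\subsection{Proof of Corollary~\ref{cor}}

We may use the same $r$ for all parameters $p\in(0,1)$. For a fixed ellipse $E$, the rectangles in the definition of $h(E)$ define finitely many events up to translation by $\Z^2$. So $h(E)$ and $h^\star(E)$ are continuous in $p$. Lemma~\ref{lem:peierls} shows in particular that $0<p_c<1$.

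If $h(E)>1-\varepsilon_0$ at $p_c$ for some $E\supset B_r$, then the same holds at some $p<p_c$, and there is percolation below $p_c$. If $h^\star(E)>1-\varepsilon_0$ at $p_c$, then there is exponential decay at some $p>p_c$. Both are impossible. So \eqref{eq:critical} holds at $p_c$, and (iii) follows.

Now work in coordinates where $G$ is invariant under a rotation of order at least $3$. Its order is $3$, $4$ or $6$, so we may take its angle to be $2\pi/3$ or $\pi/2$. Let $a\ge b$ be the semi-axes of $E_k$. Let $U$ be the $10a\times a$ rectangle parallel to the major axis and centred at the fixed point of the rotation. It contains $\lfloor a/(2b)\rfloor$ rectangles of size $10a\times b$ at distance at least $b$ from each other. By (G1) and independence, each colour crosses $U$ in the long direction with probability at least $1-(1-c^{10C_0})^{\lfloor a/(2b)\rfloor}$.

The same holds for the rotated copy of $U$. But a long primal crossing of $U$ and a long dual crossing of the rotated copy cannot coexist. Hence $a/b$ is bounded, and (G2) gives the box-crossing property.\qed

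\section{A counterexample at one scale}\label{sec:example}

\begin{proposition}
There are $\Z^2$-invariant, positively associated measures $\P_n$ on the square lattice under which $e_{10}(B_n)\to1$ and $h(B_n)\to0$.
\end{proposition}

\begin{proof}
We take random horizontal stripes and displace them all vertically by the same rapidly oscillating function. Let $\xi$ and $(\xi_x)_{x\in\Z}$ be independent standard Gaussian variables. Set
\[
L=\lceil\log^2n\rceil,\quad \sigma=\frac{3n}{\sqrt{2\log n}},\quad H=\frac n{(\log n)^{1/4}},\quad g(x)=\frac{\sigma}{\sqrt L}\sum_{i=1}^L\xi_{x+i}.
\]
Independently, let each integer be a \emph{seed} with probability $1/H$. A vertex $(x,y)$ is open if, for some seed $m$,
\[
m-H-(\sigma\xi-g(x))\le y\le m+H+(\sigma\xi+g(x)).
\]
An edge is open if both its endpoints are. This defines a translation invariant measure.

The variables $\sigma\xi\pm g(x)$, $x\in\Z$, are jointly Gaussian with nonnegative covariances. By Pitt's theorem \cite{Pitt}, any such family is positively associated. The configuration is an increasing function of these variables and of the independent seeds, so it is positively associated.

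Note that $\sigma=o(H)$ and $H=o(n)$. By Gaussian tail estimates and the $L$-dependence of $g$, the following hold with probability tending to $1$.
\begin{itemize}
\item We have $|\sigma\xi|\le H/10$. For $|x|\le20n$, we have $|g(x)|\le3.1n$ and $|g(x+1)-g(x)|\le H/10$.
\item Each subinterval of $[-20n,20n]$ of length $n/100$ contains a point where $g\ge2.9n$, a point where $g\le-2.9n$, a seed, and a point at distance at least $2H$ from all seeds.
\end{itemize}
Assume this, and interpolate $g$ linearly. If $m$ is a seed, an open path follows the graph of $m+g$ over $[-20n,20n]$ within vertical distance $H$. If $m$ is at distance at least $2H$ from all seeds, a dual path does so. Therefore $y-g(x)$ varies by at most $n/10$ along any path of either colour in $B_{11n}$.

Such a path has vertical extent at most $6.3n$. If its horizontal extent is at least $n/100$, it also contains two points at horizontal distance at most $n/100$ and vertical distance at least $5.7n$. Consider a $20n\times2n$ rectangle centred at the origin, whose long side makes an angle $\varphi$ with the horizontal. If $|\sin\varphi|\ge1/2$, a long crossing has vertical extent at least $8n$. If $|\sin\varphi|<1/2$, a long crossing has horizontal extent at least $n$, while two points of the rectangle at horizontal distance at most $n/100$ have vertical distance less than $3n$. In both cases neither colour has a long crossing.

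By duality $e_{10}(B_n)\to1$, and by (G1) $h(B_n)\to0$.
\end{proof}

\end{document}
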